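\documentclass{amsart}

\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{ques}{Question}
\newtheorem*{introdisk}{Theorem \ref{DiskThm}}
\newtheorem*{introext}{Theorem \ref{ExtThm}}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\set}[1]{\left\{#1\right\}}
\newcommand{\x}{\mathbf{x}}
\DeclareMathOperator{\sign}{sign}

\title[Hadamard's Problem for Embedded Surfaces]{Complete embedded disks of negative curvature in a ball}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{53A05, 53C42, 53A10}
\keywords{Negative curvature, Hadamard's problem, Calabi--Yau problem, ruled surfaces}

\begin{document}

\begin{abstract}
We construct a complete surface of strictly negative Gauss curvature which is diffeomorphic to a disk and properly embedded in an open ball of Euclidean $3$-space. This solves Hadamard's problem for embedded surfaces. It also shows that the theorem of Colding and Minicozzi on complete embedded minimal disks has no counterpart for negatively curved surfaces. More generally, any compact embedded surface of negative curvature cut out transversally by a ball extends, with the same topology, to a complete one in a slightly larger ball.
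\end{abstract}
\maketitle

\section{Introduction}
Let $\Sigma\subset\R^3$ be a smooth surface whose Gauss curvature $K$ is everywhere negative. No linear function has a local extremum on $\Sigma$, and \emph{Hadamard's problem}, which goes back to~\cite{Hadamard}, asks whether $\Sigma$ must be unbounded when it is complete. Rozendorn~\cite{Rozendorn} built a complete bounded surface of infinite topology with $K<0$ except at isolated points. Nadirashvili~\cite{Nadirashvili} -- see also~\cite{CollinRosenberg} -- later found a complete bounded \emph{immersed} minimal disk with $K<0$. The problem for \emph{embedded} surfaces is listed as open in~\cite{Ghomi} and, to our knowledge, no bounded example of any topological type has been known; for unbounded examples see~\cite{ConnellUllman}. We show that there is one of the simplest possible type:

\begin{introdisk}
There is a complete, real-analytic surface with $K<0$ which is diffeomorphic to a disk and properly embedded in the open unit ball of $\R^3$.
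\end{introdisk}

The theory of minimal surfaces suggests the opposite answer, because there embeddedness is a very strong constraint. For instance, Bernstein and Mettler~\cite{BM} attach to a non-flat minimal surface its entropy differential, which is holomorphic exactly where $K<0$, and use it to prove a curvature estimate that holds for embedded surfaces and fails for immersed ones. Colding and Minicozzi~\cite{CM} used their own curvature estimates to prove that a complete embedded minimal surface of finite topology is proper in $\R^3$, and hence unbounded. This was extended to finite genus and countably many ends in~\cite{MPR}. Theorem \ref{DiskThm} shows that embeddedness and the sign of the curvature do not account for this rigidity.

In fact, the surface may be prescribed on almost all of the ball. Write $B_r$ for the open ball of radius $r$ about the origin.

\begin{introext}
Let $\Sigma_0\subset\bar B_1$ be a compact, connected, embedded surface with $K<0$ which meets $\partial B_1$ transversally and has $\partial\Sigma_0=\Sigma_0\cap\partial B_1$. For every $R>1$ sufficiently close to $1$ there is a complete surface $\Sigma$ with $K<0$, properly embedded in $B_R$ and diffeomorphic to the interior of $\Sigma_0$, such that $\Sigma\cap\bar B_1=\Sigma_0$.
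\end{introext}

To obtain completeness we make the surface avoid, one after another, the flat disks of a labyrinth. This strategy, and the labyrinth, are due to Alarc\'on, Globevnik and L\'opez~\cite{AGL}, who treat complex hypersurfaces and move them off the obstacles with automorphisms of $\mathbb{C}^n$. There is no comparable supply of ambient maps preserving negative curvature. Our substitute is Proposition \ref{CapProp}: the part of an embedded negatively curved surface above a plane may be replaced by one which leaves the ball within an arbitrarily thin slab.

The proof treats the height as time, so that the surface becomes a moving plane curve. In Section \ref{TrackSec} we show that such a curve may be given an outward impulse and then left to move at nearly constant velocity. No flat points appear, provided the velocity has only degenerate critical points. In Section \ref{ClearSec} we use four such impulses to move an arbitrary embedded curve off a disk. The theorems are proved in Section \ref{MainSec}, and the labyrinth is constructed in Appendix \ref{LabSec}.

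\section{Surfaces Swept Out by Plane Curves}\label{TrackSec}

\subsection{Definitions}
We use coordinates $(x,y,t)$ on $\R^3=\R^2\times\R$ and let $D\subset\R^2$ be the closed unit disk. For $a,b\in\R^2$ put $[a,b]=a_1b_2-a_2b_1$, and let $J$ be the rotation by $\pi/2$, so that $[a,Jb]=\langle a,b\rangle$.

A \emph{curve} is a smooth immersion $\gamma=(x,y):C\to\R^2$ of a finite union $C$ of closed intervals and circles. The points of $\partial C$ are its \emph{endpoints}. We write $s$ for the parameter and
$$\kappa=[\gamma',\gamma''].$$
The zeros of $\kappa$ are the \emph{inflection points}. A vector $E$ \emph{points outward} at a point of $\gamma$ if $[\gamma',E]\,\kappa<0$ there. This does not depend on the parameter or on the orientation of the plane.

A \emph{track} is a smooth map $X:C\times[t_0,t_1]\to\R^2$ such that each $X(\cdot,t)$ is a curve. It sweeps out the immersed surface $(s,t)\mapsto(X(s,t),t)$. The second fundamental form of this surface is a non-zero multiple of $L\,ds^2+2M\,ds\,dt+N\,dt^2$, where
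$$L=[X_s,X_{ss}],\qquad M=[X_s,X_{st}],\qquad N=[X_s,X_{tt}].$$
Hence $K<0$ if and only if
\begin{equation}\label{NegCurv}
M^2-LN>0.
\end{equation}
In that case $L$ and $M$ have no common zero. A track is \emph{admissible} if it satisfies \eqref{NegCurv} and each of its curves is embedded and has its endpoints outside $D$.

Let $X^0$ be an admissible track with final curve $\gamma:C\to\R^2$. A \emph{continuation} of $X^0$ is an admissible track which starts, at the final time of $X^0$, with the restriction of $\gamma$ to some $C'\subset C$ containing $\gamma^{-1}(D)$, and whose surface joins that of $X^0$ smoothly. Thus we are allowed to discard parts of the curve outside $D$. An \emph{evolution} is a finite chain of continuations.

Extending $X^0$ smoothly gives continuations of arbitrarily short duration, and these remain admissible under small perturbations near their final time. We may therefore always put the final curve in general position, while keeping any of its $C^2$-open properties.

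Finally, we call a smooth function $w$ of one variable \emph{terraced} if $w''=0$ wherever $w'=0$. This does not depend on the parameter. A smooth function which is weakly monotone near each point is terraced. Hence every continuous function on a compact interval is a uniform limit of terraced ones: use finitely many monotone pieces separated by short constant pieces. If the function is already smooth and terraced near the ends of the interval, then it need not be changed on fixed neighborhoods of them.

\subsection{Changing the velocity}
From now on, the final time of the given admissible track $X^0$ is normalized to be $0$, and
$$\gamma=X^0(\cdot,0),\qquad V=X^0_t(\cdot,0).$$
By \eqref{NegCurv},
\begin{equation}\label{Twist}
[\gamma',V']\neq0\quad\mbox{at every inflection point of }\gamma.
\end{equation}

\begin{lem}\label{KickLem}
Let $W:C\to\R^2$ be smooth, let $T>0$, and put $X^*=\gamma+tW$ for $0\leq t\leq T$. Suppose that:
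\begin{enumerate}
\item\label{KickSign} The function $\lambda=[\gamma',W-V]$ vanishes near the inflection points, and $\lambda\kappa\leq0$;
\item\label{KickEmb} Each $X^*(\cdot,t)$ is an embedded curve with endpoints outside $D$;
\item\label{KickFlat} The coefficients $L^*$ and $M^*=[\gamma',W']$ of $X^*$ have no common zero.
\end{enumerate}
Then $X^0$ has continuations $X$ on $C\times[0,T]$ with $X(\cdot,t)$ arbitrarily $C^2$-close to $X^*(\cdot,t)$, uniformly in $t$.
\end{lem}
\begin{proof}
Extend $X^0$ smoothly a little beyond $t=0$ and beyond $\partial C$. Replacing $X^0(s,t)$ by $X^0(s+t\beta(s),t)$ adds $\beta\gamma'$ to $V$ and changes neither the surface nor $\lambda$. So we may assume that
$$W-V=\lambda\,|\gamma'|^{-2}J\gamma'.$$
Let $\chi$ be a smooth non-decreasing function, equal to $0$ near $(-\infty,0]$ and to $1$ near $[1,\infty)$, and put $Y=-L^*JX^*_s$. For small $\epsilon,\delta>0$ define $X$ by the conditions $X=\gamma$ and $X_t=V$ at $t=0$, and
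$$X_{tt}=\bigl(1-\chi(t/\epsilon)\bigr)X^0_{tt}+\chi(t/\epsilon)\,\delta Y+\epsilon^{-1}\chi'(t/\epsilon-1)(W-V).$$
Then $X=X^0$ near $t=0$. Integrating gives
\begin{align*}
X&=\gamma+O(\epsilon), & X_t&=V+\chi(t/\epsilon-1)(W-V)+O(\epsilon) &&\mbox{for }t\leq2\epsilon,\\
X&=X^*+O(\epsilon+\delta), & X_t&=W+O(\epsilon+\delta) &&\mbox{for }t\geq2\epsilon,
\end{align*}
and these estimates may be differentiated in $s$. By \eqref{KickEmb} and compactness, it only remains to check \eqref{NegCurv}.

For $t\geq2\epsilon$ we have $N=-\delta L^*\langle X_s,X^*_s\rangle$. So, when $\delta\leq1$,
$$M^2-LN\geq\delta\left(M^2+LL^*\langle X_s,X^*_s\rangle\right).$$
As $\epsilon,\delta\to0$, the bracket tends uniformly to $(M^*)^2+(L^*)^2|X^*_s|^2$, which is positive by \eqref{KickFlat}. Fix $\delta$ so that the bracket is positive for all small $\epsilon$.

For $t\leq\epsilon$, let $M_0$ and $N_0$ be the coefficients of $X^0$ at $t=0$ and write $\chi=\chi(t/\epsilon)$. Then
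$$M^2-LN=(1-\chi)\left(M_0^2-\kappa N_0\right)+\chi\left(M_0^2+\delta\kappa^2|\gamma'|^2\right)+O(\epsilon).$$
This is positive for small $\epsilon$, by \eqref{NegCurv} for $X^0$ and by \eqref{Twist}.

For $\epsilon\leq t\leq2\epsilon$,
$$M^2-LN=M^2+\delta\kappa^2|\gamma'|^2-\epsilon^{-1}\chi'(t/\epsilon-1)\,\lambda L\,\frac{\langle X_s,\gamma'\rangle}{|\gamma'|^2}+O(\epsilon).$$
On the support of $\lambda$, the function $\kappa$ is bounded away from zero and $L=\kappa+O(\epsilon)$. There the second term has a positive lower bound and, as $\lambda L\leq0$, the third contributes a non-negative amount. Off the support of $\lambda$, the third term vanishes and $M=M_0+O(\epsilon)$, so \eqref{Twist} applies again.
\end{proof}

\subsection{Pushing convex arcs}
A first consequence is that arcs without inflection points may be pushed outward by any terraced function. They need not remain convex.

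\begin{lem}\label{PushLem}
Let $A_1,\ldots,A_n\subset C$ be disjoint closed arcs without inflection points, and suppose $\gamma(A_i)$ is the graph of a function $f_i$ in suitable Cartesian coordinates. Let $g_i$ be terraced functions which vanish near the ends of $A_i$ and satisfy $g_if_i''\leq0$. Obtain $\gamma_\sigma$ from $\gamma$ by replacing each $f_i$ by $f_i+\sigma g_i$. If $\gamma_\sigma$ is embedded for $0\leq\sigma\leq1$, then $X^0$ has continuations of arbitrarily short duration whose final curves are arbitrarily $C^2$-close to $\gamma_1$.
\end{lem}
\begin{proof}
Write $\gamma_\sigma=\gamma+\sigma G$. We apply Lemma \ref{KickLem} with $W=V+\Lambda G$ and $T=1/\Lambda$, for $\Lambda$ large. Since $X^*(\cdot,t)=\gamma_{\Lambda t}+O(1/\Lambda)$ in $C^2$, Item \eqref{KickEmb} holds.

Off the arcs we have $\lambda=0$, $M^*=[\gamma',V']$ and $L^*=\kappa+O(1/\Lambda)$, so Item \eqref{KickFlat} holds there by \eqref{Twist}. On $A_i$, in the graph parameter, $\kappa=f_i''$ and
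$$\lambda=\Lambda g_i,\qquad M^*=[\gamma',V']+\Lambda g_i',\qquad L^*=f_i''+\Lambda t\,g_i''+O(1/\Lambda).$$
This gives Item \eqref{KickSign}. At a zero of $M^*$ we have $g_i'=O(1/\Lambda)$. As $g_i$ is terraced, compactness gives $g_i''=o(1)$ at these points, and so $L^*=f_i''+o(1)\neq0$.
\end{proof}

\section{Moving an Embedded Curve Off a Disk}\label{ClearSec}
The purpose of this section is to prove:

\begin{prop}\label{ClearProp}
Every admissible track has an evolution of arbitrarily short duration whose final curve is disjoint from $D$.
\end{prop}

The curve will be carried away, approximately, by the diffeomorphisms
\begin{equation}\label{Shear}
(x,y)\mapsto(x+\sigma,\;y+\sigma m(x)),\qquad 0\leq\sigma\leq4,
\end{equation}
for a suitable function $m$. For Lemma \ref{KickLem} to apply, the vector $(1,m(x))$ must point outward, or be nearly tangent, at every point. We arrange this in two steps.

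\subsection{Removing the left tips}
A \emph{tip} of a curve is a point where $x'=0$. It is a \emph{right tip} if $x''<0$ and a \emph{left tip} if $x''>0$. At a right tip every vector $(1,m)$ points outward, while at a left tip none does.

\begin{lem}\label{TipLem}
Every admissible track has an evolution of arbitrarily short duration whose final curve lies in $\set{|x|<2}$ and has only right tips.
\end{lem}
\begin{proof}
By general position, each tip of $\gamma$ is an interior left or right tip. We may also assume that the horizontal line $\set{y=y_j}$ through each left tip is transverse to $\gamma$ and contains no other tip, no endpoint and no inflection point. Near such a line $\gamma$ is a finite union of graphs $x=f(y)$ with $f''(y_j)\neq0$.

Suppose that one of these has $f''(y_j)<0$. Then $f'(y_j)\neq0$. Choose a compactly supported terraced function $g_0\geq0$ with $g_0''(0)>|f''(y_j)|$, and put $g(y)=\mu^2g_0((y-y_j)/\mu)$. For small $\mu$, adding $\sigma g$ to $f$, with $0\le\sigma\le1$, creates no tips and no self-intersections, and $(f+g)''(y_j)>0$. Apply Lemma \ref{PushLem} to all these graphs. We reach a curve whose left tips lie in the interiors of disjoint strips $\set{|y-y_j|\leq\rho}$, and whose other tips are right tips. Over a neighborhood of each strip this curve consists of graphs $x=f(y)$ with $f''>0$, and $f'\neq0$ on the two boundary lines.

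Let $\varphi\geq0$ be a terraced function of $y$ which is positive exactly on the intervals $|y-y_j|<\rho$. We take it equal to $e^{-1/d}$ near their ends, where $d=\rho-|y-y_j|$. Apply Lemma \ref{PushLem} with $g=-S\varphi$ on all the graphs in the strips, for $S$ large. The curves $\gamma_\sigma$ are embedded, being images of $\gamma$ under the diffeomorphisms $(x,y)\mapsto(x-\sigma S\varphi(y),y)$.

Consider a tip of $\gamma_1$ which lies in a strip and has $|x|\leq2$. There $S\varphi$ is bounded independently of $S$, so $d\to0$ as $S\to\infty$. Hence $S|\varphi'|=|f'|$ is bounded away from zero, while $\varphi''/|\varphi'|\to+\infty$. It follows that $f''-S\varphi''<0$. Thus, for $S$ large, all tips of $\gamma_1$ in $\set{|x|\leq2}$ are right tips. This property is $C^2$-open, so the final curve of the continuation may be taken to have it. To finish, we discard a neighborhood of the part of that curve in $\set{|x|\geq2}$.
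\end{proof}

\subsection{Adjusting the convexity}
Away from its tips a curve is locally a graph over the $x$-axis, and we write
$$p=\frac{dy}{dx},\qquad q=\frac{d^2y}{dx^2}.$$
There the vector $(1,m)$ points outward if and only if $(m-p)q<0$.

We say that an embedded curve in $\set{|x|<2}$ is \emph{prepared} if there are a terraced function $m$ on $[-2,2]$, a number $\epsilon>0$, and finitely many disjoint closed arcs $\Gamma_k\subset C$ whose interiors contain all the tips, such that:
\begin{enumerate}
\item[(P1)] The vector $(1,m(x))$ points outward on each $\Gamma_k$. At every other point, either it points outward or $|m(x)-p|<\epsilon$;
\item[(P2)] Two distinct points with the same abscissa are more than $8\epsilon$ apart, unless they are interior to the same $\Gamma_k$;
\item[(P3)] At each endpoint, $x+m(x)y>\epsilon|y|$.
\end{enumerate}
By compactness, being prepared is a $C^2$-open condition.

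\begin{lem}\label{PrepLem}
Every admissible track has an evolution of arbitrarily short duration whose final curve is prepared.
\end{lem}
\begin{proof}
We may assume that $\gamma$ is as in Lemma \ref{TipLem}. By general position, its tips, inflection points and endpoints are finitely many distinct points with distinct abscissae, and no endpoint has $y=0$.

\emph{Step 1: The arcs $\Gamma_k$.} Let $x_k$ be the abscissae of the tips. Choose $c$ large, and then $\rho$ small, so that the intervals $I_k=[x_k-3\rho,x_k]$ are disjoint and the following holds. Over $I_k$ there are no endpoints or inflection points, and the curve consists of graphs with $|p|<c$ together with the two branches which meet at the tip. The upper branch has $q<0$ and slope $p_-<-c$, and the lower branch has $q>0$ and slope $p_+>c$.

Let $\Gamma_k$ be the part of these two branches over $[x_k-\rho,x_k]$. Let $\Gamma_k^+\supset\Gamma_k$ consist of the upper branch over $[x_k-2\rho,x_k]$ and the lower branch over $I_k$. The pairs of points considered in (P2) form a compact set. So we may fix $\epsilon\in(0,1)$ such that they are more than $10\epsilon$ apart, and such that each endpoint is more than $3\epsilon$ away from $D$ and from the $x$-axis.

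\emph{Step 2: The function $m$.} Removing the interiors of the $\Gamma_k^+$ leaves finitely many graphs over compact intervals. On them $|q|<Q$ for some $Q$. Fix $\eta\in(0,1)$ with $14Q\eta<\epsilon/4$. Divide these graphs into \emph{cells}, each lying over an interval of length at most $\eta$ and having no inflection point in its interior, and mark a point over the middle third of each cell. We call the ends of the cells and the marked points \emph{nodes}. They may be chosen to have distinct abscissae.

Next, choose a short segment of $\gamma$, of length less than $\epsilon$, at each endpoint. These segments will be discarded at the end of the proof, and we call their inner ends the \emph{new endpoints}. We take the abscissae of the new endpoints to be distinct from each other and from those of the nodes, and to lie outside the $I_k$.

There is a continuous function $m_0$ on $[-2,2]$ such that:
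\begin{itemize}
\item $m_0(x)=p$ at each node;
\item $m_0(x)=(2+2/\epsilon)\sign y$ at each new endpoint;
\item $p_-\leq m_0\leq p_+$ on $[x_k-3\rho,x_k)$ and $|m_0|<c$ on $[x_k-\rho,x_k]$.
\end{itemize}
Indeed, the slope at a node over $I_k$ is $p_-$, or $p_+$, or lies in $(-c,c)$, and only the last case occurs over $[x_k-\rho,x_k]$. Let $m$ be a terraced function with $|m-m_0|<\epsilon/4$, and with $|m|<c$ on each $[x_k-\rho,x_k]$. Then (P1) holds on each $\Gamma_k^+$. These arcs will not be pushed.

\emph{Step 3: The push.} Consider a cell over $[a,b]$ whose marked point lies over $e$. The set $F\subset[a,b]$ on which $|m-p|\geq\epsilon/2$ is a compact subset of $(a,e)\cup(e,b)$. Choose a smooth function $h$ on $[a,b]$ with
$$h(a)=0,\qquad |h'|\leq Q,\qquad h'=-Q\sign(m-p)\mbox{ on }F.$$
In particular, $|h|\leq Q\eta$. Choose cutoff functions $\chi_1,\chi_2$ with values in $[0,1]$ and compact supports in $(a,e)$ and $(e,b)$, such that $\chi_1+\chi_2=1$ near $F$ and $\int\chi_i\geq(b-a)/6$. With $\pm$ the sign of $q$ on $(a,b)$, define $g$ by $g(a)=0$ and
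$$g'=\chi_1(h\mp\alpha_1)+\chi_2(h\pm\alpha_2).$$
For constants $\alpha_i\geq2Q\eta$ the two terms have opposite signs. Start with $\alpha_1=\alpha_2=2Q\eta$ and increase one of them until $\int g'=0$. As the integrals of the $\chi_i$ differ by a factor of at most $4$, the resulting constants are at most $13Q\eta$.

Thus $g$ has compact support in $(a,b)$ and
$$gq\leq0,\qquad |g'|\leq14Q\eta<\epsilon/4,\qquad |g|<\epsilon/4.$$
It is weakly monotone near each point, and so it is terraced. On $F$, the function $m-(p+g')$ has the sign of $m-p$, while $q+g''=q+h'$ has the opposite sign. Off $F$ we have $|m-(p+g')|<\epsilon$. Hence adding $g$ to each cell gives a curve $\gamma_1$ which satisfies (P1).

By the choice of $\epsilon$, the intermediate curves $\gamma_\sigma$ satisfy (P2) and are embedded, and their end segments lie outside $D$. At the new endpoints of $\gamma_1$ we have $|y|>\epsilon$ and $m\sign y>\epsilon+2/\epsilon$, which gives (P3). It remains to apply Lemma \ref{PushLem} and to discard the end segments.
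\end{proof}

\subsection{The shear}
\begin{proof}[Proof of Proposition \ref{ClearProp}]
By Lemma \ref{PrepLem} we may assume that $\gamma$ is prepared. We will apply Lemma \ref{KickLem} with
$$W=\Lambda(1,w),\qquad T=4/\Lambda,$$
where $\Lambda$ is large and $w$ is a function on $C$ close to $m(x)$.

Let $C_0$ be the complement of the interiors of the $\Gamma_k$, and use $x$ as the parameter on $C_0$. There $\kappa=q$ and
$$\lambda=\Lambda(w-u),\qquad\mbox{where}\qquad u=p+\Lambda^{-1}[\gamma',V].$$
By (P1) and compactness, for $\Lambda$ large the vector $\Lambda(1,m)-V$ points outward on each $\Gamma_k$, and at every point of $C_0$,
\begin{equation}\label{Alternative}
(m-u)q<0\qquad\mbox{or}\qquad|m-u|<\epsilon.
\end{equation}
Fix such a $\Lambda$. At an inflection point $\gamma''=0$, so $u'=\Lambda^{-1}[\gamma',V']\neq0$ by \eqref{Twist}. Hence the inflection points have a neighborhood $Z$, a finite union of closed arcs disjoint from the $\Gamma_k$, on which $u'\neq0$ and $|m-u|<\epsilon$.

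We claim that there is a smooth function $w$ on $C$, terraced on $C_0$, such that
\begin{equation}\label{wCond}
\begin{gathered}
|w-m|<\epsilon\mbox{ on }C,\qquad w=m\mbox{ near each }\Gamma_k,\\
w=u\mbox{ on }Z,\qquad (w-u)q<0\mbox{ on }C_0\setminus Z.
\end{gathered}
\end{equation}
Let $\zeta\geq0$ be a smooth function which vanishes exactly on $Z$. By \eqref{Alternative}, near each point of $C$ the conditions \eqref{wCond} are met either by $m$ or by $u-\mu\zeta q$ with $\mu>0$ small. As the conditions are convex, a partition of unity gives a global solution. This solution is terraced near $Z$, where it has no critical points, and near the ends of the $\Gamma_k$, where it equals $m$. On the rest of $C_0$ only the strict inequalities are required, so there we may replace it by a terraced approximation. This proves the claim.

Item \eqref{KickSign} of Lemma \ref{KickLem} is now clear. For the other two, write $\sigma=\Lambda t\in[0,4]$, so that $X^*=(x+\sigma,y+\sigma w)$. On $C_0$ this curve is locally a graph, and on $\Gamma_k$ it is the image of $\gamma$ under \eqref{Shear}. So it is immersed, and it is injective on each $\Gamma_k$. Two other points can only meet if they have the same abscissa. Their vertical separation then changes by less than $8\epsilon$, so they do not meet, by (P2). At an endpoint, (P3) gives $x+wy>0$, so $|X^*|$ increases with $\sigma$. This verifies Item \eqref{KickEmb}.

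On $C_0$ we have
$$M^*=\Lambda w',\qquad L^*=q+\sigma w''.$$
A zero of $w'$ lies outside $Z$ and is a zero of $w''$, so $L^*=q\neq0$ there. On $\Gamma_k$,
$$M^*=\Lambda\,m'(x)(x')^2,\qquad L^*=\kappa+\sigma\,m''(x)(x')^3.$$
As $m$ is terraced, $L^*=\kappa\neq0$ at each zero of $M^*$. This verifies Item \eqref{KickFlat}. Finally, $X^*(\cdot,T)$ lies in $\set{x>2}$, so Lemma \ref{KickLem} gives the required continuation.
\end{proof}

\section{Complete Embedded Surfaces in a Ball}\label{MainSec}
We first record the form of the convex hull property that controls the topology.

\begin{lem}\label{HullLem}
Let $S\subset\R^3$ be a surface without boundary with $K<0$, and let $U$ be open and convex. Then the inclusion of each component of $S\cap U$ into $S$ is injective on $\pi_1$.
\end{lem}
\begin{proof}
Otherwise, some simple closed curve in that component bounds a disk in $S$ which is not contained in $U$. As no non-constant linear function has a local maximum on $S$, this disk lies in the convex hull of its boundary, and so in $U$. This is a contradiction.
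\end{proof}

\subsection{Emptying a cap}
Fix a compact, connected, embedded surface $\Sigma_0\subset\bar B_1$ with $K<0$ which meets $\partial B_1$ transversally and has $\partial\Sigma_0=\Sigma_0\cap\partial B_1$. For $r>1$, an \emph{$r$-extension} is a connected surface $\Sigma$ without boundary and with $K<0$, properly embedded in $B_r$, such that $\Sigma\cap\bar B_1=\Sigma_0$ and $\pi_1(\Sigma_0)\to\pi_1(\Sigma)$ is an isomorphism. Adding a collar to $\Sigma_0$ gives an $r_0$-extension for some $r_0>1$. All fundamental groups below are based in $\Sigma_0$.

\begin{prop}\label{CapProp}
Let $\Sigma$ be an $r$-extension, let $\nu$ be a unit vector, and let $1<a<b<r'<r$. Then there is an $r'$-extension $\Sigma'$ such that
$$\Sigma'\subset\set{\langle\x,\nu\rangle<b}\qquad\mbox{and}\qquad\Sigma'\cap\set{\langle\x,\nu\rangle\leq a}\subset\Sigma.$$
\end{prop}
\begin{proof}
Let $t=\langle\x,\nu\rangle$, and let $t_0\in(a,b)$ be a regular value of $t$ on $\Sigma$. The sign of $K$ is invariant under affine maps, so we may choose the coordinates $x,y$ so that $\bar B_{r'}\cap\set{t=t_0}=D\times\set{t_0}$. As $t_0>0$,
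\begin{equation}\label{Cylinder}
\bar B_{r'}\cap\set{t\geq t_0}\subset D\times\R.
\end{equation}
If $\Sigma$ misses $D\times\set{t_0}$, then we take $\Sigma'$ to be the component of $\Sigma\cap B_{r'}$ containing $\Sigma_0$ and use Lemma \ref{HullLem}.

Otherwise, a neighborhood of $\Sigma\cap(D\times\set{t_0})$ in $\Sigma\cap\set{t\leq t_0}$ is swept out by an admissible track. Proposition \ref{ClearProp} gives an evolution of this track, of duration less than $b-t_0$, whose final curve misses $D$. Attach the surfaces it sweeps out to $\Sigma\cap\set{t\leq t_0}$, and let $S$ be the interior of the result. Then $S$ is a smooth embedded surface in $\set{t<b}$ with $K<0$. The boundary points that were removed have $t\geq t_0$ and lie outside $D\times\R$. So $S\cap B_{r'}$ is properly embedded in $B_{r'}$, by \eqref{Cylinder}. Let $\Sigma'$ be its component containing $\Sigma_0$.

Each attached piece is a product, so $\pi_1(S)=\pi_1(\Sigma\cap\set{t<t_0})$. By Lemma \ref{HullLem}, the last two arrows in
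$$\pi_1(\Sigma_0)\to\pi_1(\Sigma')\to\pi_1(S)=\pi_1(\Sigma\cap\set{t<t_0})\to\pi_1(\Sigma)$$
are injective. As the composition is an isomorphism, so is the first arrow.
\end{proof}

\subsection{Completeness}

\begin{thm}\label{ExtThm}
Let $\Sigma_0\subset\bar B_1$ be a compact, connected, embedded surface with $K<0$ which meets $\partial B_1$ transversally and has $\partial\Sigma_0=\Sigma_0\cap\partial B_1$. For every $R>1$ sufficiently close to $1$ there is a complete surface $\Sigma$ with $K<0$, properly embedded in $B_R$ and diffeomorphic to the interior of $\Sigma_0$, such that $\Sigma\cap\bar B_1=\Sigma_0$.
\end{thm}
\begin{proof}
Let $\Sigma^0$ be an $r_0$-extension, let $1<R<r_0$, and choose $r_0>r_1>r_2>\cdots>R$. Take the disks $\Delta_n\subset\set{\langle\x,\nu_n\rangle=b_n}$ of Lemma \ref{LabLem}. Choose $a_n\in(1,b_n)$ so close to $b_n$ that $a_n\to R$ and
$$\Delta_1\cup\cdots\cup\Delta_{n-1}\subset\set{\langle\x,\nu_n\rangle\leq a_n}.$$
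Obtain the $r_n$-extension $\Sigma^n$ from $\Sigma^{n-1}$ by applying Proposition \ref{CapProp} with $\nu_n$, $a_n$ and $b_n$. By induction, $\Sigma^n$ misses $\Delta_1,\ldots,\Delta_n$.

Fix $\rho<R$. For $n$ large, $\Sigma^n\cap B_\rho$ is contained in $\Sigma^{n-1}\cap B_\rho$. As both are properly embedded surfaces in $B_\rho$, the first is a union of components of the second. Only finitely many components meet a given compact subset of $B_\rho$. Hence the sequence $\Sigma^n$ is eventually constant on each compact subset of $B_R$. Its limit is properly embedded in $B_R$, has $K<0$ and misses every $\Delta_n$. Let $\Sigma$ be the component of the limit which contains $\Sigma_0$.

A divergent path in $\Sigma$ tends to $\partial B_R$ and misses the disks, so it has infinite length by Lemma \ref{LabLem}. Thus $\Sigma$ is complete.

For $1<\rho<R$, the component of $\Sigma\cap B_\rho$ containing $\Sigma_0$ is a component of $\Sigma^n\cap B_\rho$ for $n$ large. By Lemma \ref{HullLem}, the inclusion of $\Sigma_0$ into it is an isomorphism on $\pi_1$. These components exhaust $\Sigma$, so $\pi_1(\Sigma_0)\to\pi_1(\Sigma)$ is an isomorphism. Therefore $\Sigma$ is obtained from $\Sigma_0$ by attaching a half-open annulus to each boundary circle.
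\end{proof}

\begin{thm}\label{DiskThm}
There is a complete, real-analytic surface with $K<0$ which is diffeomorphic to a disk and properly embedded in the open unit ball of $\R^3$.
\end{thm}
\begin{proof}
Apply Theorem \ref{ExtThm} to the disk $\set{t=xy}\cap\bar B_1$ and rescale. This gives a smooth example. For maps of the open disk into $B_1$, being a proper embedding, being complete and having $K<0$ are open conditions in the strong $C^2$ topology. Real-analytic maps are dense in that topology by Whitney's approximation theorem~\cite{Whitney}.
\end{proof}

\begin{rem}
Theorem \ref{ExtThm} applies to pieces of any properly embedded minimal surface without umbilic points, that is, with holomorphic entropy differential~\cite{BM}. The catenoid gives complete bounded embedded annuli, and Scherk's singly periodic surface gives examples of arbitrarily large genus. By~\cite{CM}, none of these extensions can be minimal.
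\end{rem}

\begin{rem}
Projective charts preserve the sign of the determinant of the second fundamental form, and distort lengths by bounded factors on compact sets. So every ball in a three-dimensional space form of curvature $c$ contains a complete embedded disk with $K<c$.
\end{rem}

The construction uses nearly developable strips, on which one principal curvature is much smaller than the other. It therefore does not address the following:

\begin{ques}
Must a complete embedded disk in $\R^3$ be unbounded if its principal curvatures satisfy $-C\leq k_1/k_2\leq-1/C$ for some constant $C\geq1$?
\end{ques}

\appendix
\section{The Labyrinth}\label{LabSec}
The following is a version of the construction in~\cite{AGL}. We include a proof because we need the disks in a particular order.

\begin{lem}\label{LabLem}
Let $R>1$. There are unit vectors $\nu_n$, numbers $b_n\in(1,R)$ with $b_n\to R$, and closed disks $\Delta_n\subset B_R\cap\set{\langle\x,\nu_n\rangle=b_n}$ such that:
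\begin{enumerate}
\item\label{LabOrder} $\Delta_j\subset\set{\langle\x,\nu_n\rangle<b_n}$ for all $j<n$;
\item\label{LabLength} Every path in $B_R$ which tends to $\partial B_R$ and misses all the $\Delta_n$ has infinite length.
\end{enumerate}
\end{lem}
\begin{proof}
Let $0<\theta<1/2$. A maximal $\theta$-separated subset of the unit sphere is $\theta$-dense, and the number of its points within distance $5\theta$ of any given point is at most an absolute constant $n_0$. By greedy coloring, it is a union of $n_0$ sets, each of which is $5\theta$-separated. Let $A_{k,0},\ldots,A_{k,n_0-1}$ be these sets for $\theta_k=\theta_1/k$. Define
$$\rho_k=R\prod_{j\geq k}(\cos3\theta_j)^{n_0},\qquad b_{k,i}=\rho_k(\cos3\theta_k)^{-i}.$$
As $\sum\theta_k^2<\infty$, the $\rho_k$ increase to $R$, and $\rho_1>1$ if $\theta_1$ is small. For each $\nu\in A_{k,i}$ take the disk consisting of the points of $\set{\langle\x,\nu\rangle=b_{k,i}}$ which make an angle of at most $2\theta_k$ with $\nu$. Number all these disks in order of non-decreasing $b_{k,i}$.

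On a disk of the layer $(k,i)$ we have $|\x|\leq b_{k,i}/\cos2\theta_k$. This is less than the radius $b_{k,i}/\cos3\theta_k$ of the next layer, which proves \eqref{LabOrder} for disks in different layers. If $\nu\in A_{k,i}$ and $\x$ lies in another disk of the same layer, then $\x$ makes an angle of at least $3\theta_k$ with $\nu$. So $\langle\x,\nu\rangle\leq|\x|\cos3\theta_k<b_{k,i}$, which completes the proof of \eqref{LabOrder}.

Consider a path in $\bar B_{\rho_{k+1}}\setminus B_{\rho_k}$ from the inner sphere to the outer one, and suppose its length is less than $\theta_k$. Its radial projection then stays within $2\theta_k$ of a point $\nu$ of some $A_{k,i}$. The function $\langle\x,\nu\rangle$ is at most $b_{k,i}$ at the start of the path and at least $\rho_{k+1}\cos2\theta_k>b_{k,i}$ at its end. So the path meets the disk belonging to $\nu$. As $\sum\theta_k=\infty$, this proves \eqref{LabLength}.
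\end{proof}

\end{document}
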